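\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Theorem}[Lemma]{Theorem}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\lift}[2]{\langle #1;#2\rangle}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

\title{The Fluctuation Exponent of First Passage Percolation on $\Z^d$ Tends to Zero with the Dimension}
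\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On an arbitrary graph, the spread of a first passage time is controlled by the extra cost of a second, disjoint route.
We combine this with the translation invariance of the lattice.
Our main result concerns IID traversal times on $\Z^d$, for instance Exponentials.
For all large $d$, the passage time to $x$ differs from the time constant $\mu(x)$ by at most order $|x|^{60/\sqrt{\log d}}$.
This holds in every direction and needs no hypothesis on the limit shape.
So the fluctuation exponent, and the error exponent in the shape theorem, tend to $0$ as $d\to\infty$.
\end{abstract}

{\em Key words and phrases:} first passage percolation, concentration, fluctuation exponent, high dimension, additive energy.

\section{Introduction}

Aldous \cite{aldous} determined when a first passage percolation (FPP) time $X$ on a general weighted graph is weakly concentrated.
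For Exponential(1) edges he also obtained $\mathrm{s.d.}(X)\le\sqrt{\Ex X}$ on every graph, and contrasted this with the exponent $1/3$ conjectured for $\Z^2$.
On $\Z^d$ one expects a spread of order $(\Ex X)^{\chi_d}$, where $\chi_d\to0$ because more and more routes compete as $d$ grows.
We prove an upper bound of this form.
The result and its background are in section \ref{sec:model}, and the proof occupies the sections after that.
We begin with four short lemmas which make no reference to the lattice.

\subsection{The cost of a second route}

Take a finite graph with a source and a sink, whose edges (directed or not, possibly multiple) have independent nonnegative traversal times.
Let $T$ be the least time of a path from source to sink, attained by a self-avoiding path $\gamma$.
The {\em regret} of a source--sink path is its time minus $T$.
For a set $B$ of edges, the {\em slack} $\Delta(B)$ is the least total regret of a family of source--sink paths such that each edge of $\gamma\cap B$ is missed by some member of the family.
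Clearly
\begin{equation}\label{subadd}
\Delta(B\cup B')\le\Delta(B)+\Delta(B').
\end{equation}
Write $m_B$ for a conditional median of $T$ given the times outside $B$.

\begin{Lemma}\label{L:slack}
For $g>0$ and integer $L\ge1$,
\[ \Pr(|T-m_B|>3Lg)\le 2e^{-L}+4\,\Pr(\Delta(B)>g). \]
\end{Lemma}
The idea that two comparable independent routes force concentration is due to Dekking and Host \cite{DH}; see \cite{BZ} for its use in FPP.
The first half of the proof is the augmenting path construction of \cite{suurballe}.

\head{Proof.}
We first find two paths with no common edge in $B$ and total regret at most $\Delta(B)$.
Give a traversal $x\to y$ the {\em reduced cost} equal to its time plus $D(x)-D(y)$, where $D$ is passage time from the source.
Reduced costs are nonnegative, vanish along $\gamma$, and sum along a source--sink path to its regret.
Take a family attaining $\Delta(B)$.
Form a digraph from the edges off $\gamma$ used by the family, oriented as used, the edges of $\gamma$ reversed, and the edges of $\gamma\setminus B$ forwards.
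The set $S$ reachable from the source meets $\gamma$ in an initial segment.
Suppose $S$ misses the sink. Then the unique edge of $\gamma$ leaving $S$ is in $B$.
A member of the family misses that edge, so leaves $S$ by an edge off $\gamma$, which is impossible.
So the digraph contains a self-avoiding source--sink path.
Add it to $\gamma$, cancelling the reversed edges.
We get an integer flow of value 2 and reduced cost at most $\Delta(B)$, using each edge of $B$ at most once.
It contains the two paths.

Now condition on the times outside $B$, and let $F$ be the distribution function of $T$ and $\eta=\Pr(\Delta(B)>g)$.
On $\{T\le x-g,\ \Delta(B)\le g\}$ the event $\{T\le x\}$ occurs twice disjointly.
The BK inequality \cite{BK,AGH} gives $F(x-g)\le F(x)^2+\eta$.
So $F(x-g)\le F(x)/2+\eta$ for $x<m_B$, and $1-F(x)\le\frac23(1-F(x-g)+\eta)$ for $x\ge m_B$.
By iteration, each tail beyond distance $jg$ from $m_B$ has probability at most $(2/3)^j+2\eta$.
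Put $j=3L$ and take expectations. \qed

\subsection{Layered graphs}\label{sec:layered}

Suppose the vertices are divided into classes $V_1,V_2,\ldots$.
The {\em layer} $E_k$ consists of edges inside $V_k$ and directed edges from $V_k$ to $V_{k+1}$, and their times have no atoms.
The source and sink are attached to the first and last class by directed edges with deterministic times. (These may be negative, since adding a constant changes nothing.)
Almost surely distinct self-avoiding paths with the same endpoints have distinct times, and we discard the null set where this fails.
Write $\gamma_k$ for the first vertex of $\gamma$ in $V_{k+1}$.

A {\em run} is a set $I=E_{a+1}\cup\dots\cup E_b$, and its {\em ends} are $a$ and $b$.
Call $I$ {\em $h$-pinned} if every path with regret at most $h$ shares an edge of $I$ with $\gamma$.
The next lemma says that a pinned run shields one side from resampling on the other.

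\begin{Lemma}\label{L:pin}
Let $B,I$ be disjoint runs and let $u$ be the end of $I$ farther from $B$.
If $\Pr(|T-m_B|>h)\le\eta\le1$, then there is a function $\phi$ of the times outside $B$ such that
\[ \Pr(I\mbox{ is $2h$-pinned},\ \gamma_u\ne\phi)\le3\sqrt\eta . \]
\end{Lemma}
{\bf Proof.}
Suppose $I$ precedes $B$; the other case is the same with source and sink interchanged.
Condition on the times outside $B$.
Each vertex $w$ at which a path can enter $B$ has a unique optimal path $\alpha$ from the source. Call $\alpha_u$ the ancestor of $w$.
Optimal paths to vertices with different ancestors share no edge of $I$.
Let $T_x$ be the least time of a source--sink path entering $B$ at a vertex with ancestor $x$.
Let $F_x$ be the event that $x$ is the only ancestor with $T_x\le m_B+h$.
If $|T-m_B|\le h$ and $I$ is $2h$-pinned, then $F_{\gamma_u}$ occurs.

Put $a_x=\Pr(F_x)$ and $q=\Pr(T>m_B+h)$. For any set $S$ of ancestors, the Harris inequality gives
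\[ \sum_{x\in S}a_x\sum_{x\notin S}a_x\le
\Pr\big(\min_{x\notin S}T_x>m_B+h\big)\,\Pr\big(\min_{x\in S}T_x>m_B+h\big)\le q . \]
Averaging over a uniform random $S$ gives $\sum_{x\ne x'}a_xa_{x'}\le4q$.
Let $\phi$ maximize $a_x$. Then $(\sum_{x\ne\phi}a_x)^2\le4q$.
Removing the conditioning, the probability in the lemma is at most $\eta+2\Ex\sqrt q\le3\sqrt\eta$. \qed

\subsection{Two lemmas on product spaces}

\begin{Lemma}\label{L:guess}
Let $\omega_1,\ldots,\omega_K$ be independent, and let an event $\cA$ and finite-valued variables $Z_1,\ldots,Z_r$ be functions of them.
Let $W_i\subseteq\{1,\ldots,K\}$.
Suppose that, for each $i$ and $k\notin W_i$, $Z_i$ agrees on $\cA$ with a function of $\omega_{\ne k}=(\omega_l,\,l\ne k)$.
Then there are functions $\phi_i$ of $\omega_{W_i}$ such that
\[ \Pr(\cA,\ Z_i=\phi_i\mbox{ for all }i)\ge\Pr(\cA)^{1+rK}. \]
\end{Lemma}
{\bf Proof.}
Put $\psi(a)=a\log(1/a)$ and $\cA_z=\cA\cap\{Z_i=z\}$.
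Tensorization of entropy \cite[Chapter 4]{BLM}, applied to the indicator of $\cA_z$ given $\omega_{W_i}$, gives
\[ \Ex\,\psi(\Pr(\cA_z\mid\omega_{W_i}))\le\sum_{k\notin W_i}\Ex\,\psi(\Pr(\cA_z\mid\omega_{\ne k})). \]
Given $\omega_{\ne k}$, at most one $\cA_z$ can occur.
So by concavity the right side, summed over $z$, is at most $K\psi(\Pr(\cA))$.
Let $q_i$ be the conditional probability, given $\omega_{W_i}$, of the value that $Z_i$ actually takes.
It follows that $\Ex(\log(1/q_i)\mid\cA)\le K\log(1/\Pr(\cA))$.
Sample the $\phi_i$ from these conditional laws, using independent auxiliary randomness.
By Jensen's inequality the event in the lemma has probability $\Ex(\prod_iq_i;\cA)\ge\Pr(\cA)^{1+rK}$.
Now fix the auxiliary randomness. \qed

\begin{Lemma}\label{L:tails}
Let $F$ be a function of $M\ge3$ independent variables which changes by at most $h$ when one variable is changed.
Suppose that, for every interval of indices and every fixed value of the variables outside it, there is $m$ with $\Pr(|F-m|>h)\le M^{-10}$.
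Then $\Pr(|F-\Ex F|>xh)\le6e^{-x/24}$ for $x>0$.
\end{Lemma}
{\bf Proof.}
In each of these conditional problems $|\Ex F-m|\le2h$, so $\Pr(|F-\Ex F|>3h)\le M^{-10}$.
Let $\Psi_j(\lambda)$ be the supremum of $\log\Ex e^{\pm\lambda(F-\Ex F)}$ over both signs and all conditional problems with at most $2^j$ indices.
Revealing the two halves of an interval in turn and using Jensen's inequality gives $\Psi_{j+1}\le2\Psi_j$.
Put $a=1/\lceil\log_2M\rceil$ and $\lambda_j=(1-a)^j/(6h)$. Then $\Psi_0(\lambda_0)\le1$.
If $\Psi_j(\lambda_j)\le1$, H\"older's inequality gives
\[ \exp\Psi_{j+1}(\lambda_{j+1})\le e^{1/2}+e^2M^{-10a}\le e^{1/2}+e^2/32\le e . \]
At $j=1/a$ we have $\lambda_j\ge1/(24h)$, and Markov's inequality finishes the proof. \qed

\section{The lattice FPP model}\label{sec:model}

Give the nearest-neighbor edges of $\Z^d$ IID traversal times $\xi_e\ge0$ with
\begin{equation}\label{assume}
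\Ex e^{a\xi_e}<\infty\mbox{ for some }a>0,\qquad \Pr(\xi_e=0)<p_c(\Z^d),
\end{equation}
where $p_c$ is the bond percolation threshold.
Let $X(x,y)$ be the FPP time, extended to $\R^d$ by taking integer parts.
The {\em time constant} $\mu(x)=\lim_n\Ex X(0,nx)/n$ is a norm, and its unit ball is the {\em limit shape}.
See \cite{ADH} for background.
The upper bounds on fluctuations that we know of are as follows.
\begin{itemize}
\item Kesten \cite{kesten} and Talagrand \cite{talagrand} proved concentration on the scale $|x|^{1/2}$. Alexander \cite{alexander} proved $\Ex X(0,x)-\mu(x)=O(|x|^{1/2}\log|x|)$.
\item The variance is $O(|x|/\log|x|)$, by Benjamini, Kalai and Schramm \cite{BKS} and its extensions \cite{BR,DHS}.
\item For rotationally invariant continuum models, an exponent strictly below $1/2$ was recently obtained by Basu, Sidoravicius and Sly \cite{BSS} in the plane, and by Armstrong and Bou-Rabee \cite{AB} in all dimensions. The latter also report a lattice version, conditional on an unverified smoothness and curvature property of $\mu$.
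\end{itemize}
The predictions are much smaller.
Kim and Kosterlitz \cite{KK} conjectured $\chi_d=1/(d+1)$, while others have argued that $\chi_d=0$ above some critical dimension; see \cite{oliveira} for simulations and \cite[Chapter 3]{ADH} for the mathematical questions.
Both views imply $\chi_d\to0$.
Ben Arous and Kivimae \cite{BAK} analyze a Gaussian polymer in the limit of infinite dimension. In our main result the dimension is fixed.

\begin{Theorem}\label{Tmain}
There is an absolute constant $d_0$ such that the following holds for $d\ge d_0$, with
\[ \chi=60/\sqrt{\log d}. \]
For every distribution satisfying (\ref{assume}) there is $C<\infty$ such that
\[ \Pr\big(|X(0,x)-\mu(x)|>t|x|^{\chi}\big)\le C\,t^{-d^2/2},\qquad x\in\Z^d\setminus\{0\},\ t\ge1 . \]
In particular $\mathrm{s.d.}(X(0,x))$ and $\Ex X(0,x)-\mu(x)$ are $O(|x|^\chi)$.
\end{Theorem}
By Borel--Cantelli, almost surely $|X(0,x)-\mu(x)|\le|x|^{\chi+3/d}$ for all but finitely many $x$.
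So the boundary of the set reached by time $t$ lies within $O(t^{\chi+3/d})$ of that of the dilated limit shape.
For Exponential times this set is the Eden--Richardson growth process.

\subsection{Some preliminaries}

{\bf (a) Parameters.} Put
\[ \eps=\frac6{\sqrt{\log d}},\quad \beta=9\eps,\quad p=d^2,\quad K=\lceil d^{1/3}\rceil,\quad J=\lceil15/\eps\rceil,\quad M=K^J . \]
Inequalities involving only functions of $d$ are asserted for $d\ge d_0$. For example $M^\eps\ge d^5$ and $\log M\le6\eps^{-1}\log d$.
With $d$ fixed, a length $n$ will be large.
The meaning of ``large'', and of $O(\cdot)$ and $o(\cdot)$ as $n\to\infty$, depends only on $d$ and the law of $\xi_e$.

From now on write $\|y\|=\mu(y)$, and measure distances in this norm.
The results of \cite{kesten,talagrand,alexander} quoted above imply that for each $q$
\begin{equation}\label{known}
\Ex\big|X(x,x+y)-\|y\|\big|^q\le C_q(1+\|y\|)^{0.6q},\qquad x,y\in\R^d .
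\end{equation}
Let $\cT_n$ be the event that, within distance $n^3$ of the origin, every $\xi_e\le\log^2n$, and $|X(x,x+y)-\|y\||\le\|y\|^{0.7}$ whenever $\|y\|\ge n^\eps$.
By (\ref{assume}) and (\ref{known}), $\Pr(\cT_n^c)\le n^{-2p}$ for large $n$.

\head{(b) The cone of the norm.}
Order $\R^{d+1}$ by the cone $\cK=\{(y,\tau):\|y\|\le\tau\}$, and write $[\ba,\bb]$ for order intervals.
For $\ba=(y,\tau)$ write $\pi\ba=y$ and $\tau(\ba)=\tau$. Put
\[ \lift yc=(y,\|y\|+c),\qquad v(\ba)=(\mathrm{vol}\,[0,\ba])^{1/(d+1)}, \]
with volume normalized so that $v((0,1))=1$.
Then $v$ is increasing and homogeneous of degree one on $\cK$, and
\begin{equation}\label{v}
c\le v\lift yc\le2\|y\|+c,\qquad v\lift y{tc}\le t\,v\lift yc\quad(t\ge1).
\end{equation}
Note that $\lift ys\le\lift Yc$ if and only if $\|y\|+\|Y-y\|+s\le\|Y\|+c$.
So $v\lift Yc$ measures the room available to paths from $0$ to $Y$ whose length exceeds $\|Y\|$ by at most $c$.
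The order intervals are the Macbeath regions of $\cK$, familiar in convex geometry \cite{BL}. They will take the place of curvature assumptions.

\head{(c) Additive energy.}
For finite $D,D'\subset\Z^d$ let $E(D,D')$ be the number of solutions of $a-b=a'-b'$ with $a,b\in D$ and $a',b'\in D'$.
The following is known (see Shao \cite{shao}); we include a derivation by Bukh's dilation argument \cite{bukh}.

\begin{Lemma}\label{L:energy}
There is an absolute $c_0>0$ such that, if $D,D'$ lie in cubes of side $n^2$, $n\ge2$, and $\kappa=c_0/\log n$, then
$E(D,D')\le2(|D||D'|)^{(3-\kappa)/2}$.
\end{Lemma}
{\bf Proof.}
By Cauchy--Schwarz we may take $D=D'$. Write $E(D,D)=|D|^3/Q$.
The Balog--Szemer\'edi--Gowers theorem gives $F\subseteq D$ with $|F|\ge|D|/Q_1$ and $|F+F|\le Q_1|F|$, where $Q_1$ is an absolute power of $2Q$.
Let $k\cdot F$ denote the dilate.
Pl\"unnecke's inequality gives $|F-2\cdot F|\le|F-F-F|\le Q_1^3|F|$.
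Ruzsa's triangle inequality then gives $|F-2^k\cdot F|\le Q_1^{3k}|F|$. (All three results are in \cite{TV}.)
When $2^k>n^2$ the left side equals $|F|^2$. So $|D|\le Q_1^{3k+1}$, which gives $2Q\ge|D|^\kappa$. \qed

\head{(d) The constant to be bounded.}
Fix a cutoff $N\ge1$ and put $w(t)=t^\beta\max(1,t/N)^{0.6-\beta}$.
Then $w(at)\le a^\beta w(t)$ for $a\le1$, and $w(at)\le a^{0.6}w(t)$ for $a\ge1$.
Let $A\ge1$ be the least constant such that, for all $x,y\in\R^d$ and $c\ge1$,
\begin{equation}\label{H}
\Pr\big(\big|X(x,x+y)-\|y\|\big|>c\big)\le\rho(y,c)^p,\qquad
\rho(y,c):=\frac{A\,w(1+\|y\|)\,(v\lift yc)^\eps}{c}.
\end{equation}
It is finite by (\ref{known}).
We will show that $A$ is bounded uniformly in $N$, by showing that a large $A$ could be replaced by $A/2$.
As in \cite{AB}, the estimate being improved concerns the deviation from $\mu$ rather than from the mean.
By (\ref{v}), $\rho(y,tc)\le t^{\eps-1}\rho(y,c)$ for $t\ge1$. Integrating (\ref{H}) therefore gives
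\begin{equation}\label{L2}
\Big(\Ex\big|X(x,x+y)-\|y\|\big|^2\Big)^{1/2}\le1.5\,c\,\max(1,\rho(y,c))^2 .
\end{equation}

\subsection{Uniform estimates}

Fix $Y\in\R^d$ and $c$ such that
\begin{equation}\label{range}
n:=\|Y\|\mbox{ is large},\qquad n^{2\beta/3}\le c\le n^{0.8},
\end{equation}
and put $\bY=\lift Yc$ and $\rho=\rho(Y,c)$.
For $1\le R\le M^3$, $n^{\beta/2}\le s\le t\le2n$ and $0<\theta\le1$, let $\cU(R,t,s,\theta)$ be the event that
\[ \big|X(x,x+y)-\|y\|\big|\le2s \]
whenever $x\in\pi[-R\bY,R\bY]$ and $\ba=\lift ys$ satisfies
\begin{equation}\label{adm}
\ba\le R\bY,\qquad\tau(\ba)\le t,\qquad v(\ba)\le\theta\,v(R\bY).
\end{equation}

\begin{Lemma}\label{L:unif}
$\displaystyle\Pr\big(\cT_n\setminus\cU(R,t,s,\theta)\big)\le\Big(\rho\,\frac cs\Big(\frac tn\Big)^{\beta}R^\eps\,\theta^{\eps/2}\log d\Big)^p .$
\end{Lemma}
{\bf Proof.}
We use random chains, in the manner of the Garsia--Rodemich--Rumsey lemma.
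Put $j_0=\lfloor\log_2t\rfloor$ and $s_j=\eps2^{-\eps j}s/10$ for $0\le j\le j_0$. Then $s_j\ge1$ and $\sum s_j\le s/5$.
Let $\mathcal B_j$ be the set of pairs $(\bq,\bb)$ such that $\bq\in[-3R\bY,3R\bY]$, $\bb\in2^{-j}[\ba/8,2\ba]$ for some $\ba$ as in (\ref{adm}), and
$|X(\pi\bq,\pi\bq+\pi\bb)-\|\pi\bb\||>s_j$. Put
\[ \mathcal I=\sum_{j\le j_0}\int_{\mathcal B_j}(16/v(\bb))^{2(d+1)}\,d\bq\,d\bb . \]
For such $\bb$ we have $1+\|\pi\bb\|\le3\cdot2^{-j}t$ and $\lift{\pi\bb}{s_j}\le3\ba$. So by (\ref{H})
\[ \Pr((\bq,\bb)\in\mathcal B_j)\le\big(90\,A\,2^{-8\eps j}w(t)\,v(\ba)^\eps/(\eps s)\big)^p . \]
Also $v(\bb)\ge2^{-j-3}v(\ba)$, and the domain of integration has volume at most $(6v(R\bY))^{2(d+1)}$.
Because $2(d+1)\le\eps p/2$, we get
\[ \Ex\,\mathcal I\le\big(C\,A\,w(t)\,v(R\bY)^\eps\,\theta^{\eps/2}/(\eps s)\big)^p \]
with $C$ absolute.
Since $w(t)\le2(t/n)^\beta w(n)$, Markov's inequality shows that $\Pr(\mathcal I\ge1/4)$ obeys the stated bound.

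Suppose $\cT_n$ holds and $\mathcal I<1/4$.
Take $x=\pi\bq$ with $\bq\in[-R\bY,R\bY]$, take $\ba=\lift ys$ as in (\ref{adm}), and put $\bq'=\bq+\ba$.
Let $\bu_j,\bu_j'$, $1\le j\le j_0$, be independent and uniform on $2^{-j}[\ba/2,3\ba/4]$.
The {\em links of level 0} are $(\bq+\bu_1,\bq'-\bu_1')$ and $(\bq-\bu_1,\bq'+\bu_1')$.
The four links of level $j$, for $1\le j<j_0$, are $(\bq+\bu_{j+1},\bq+\bu_j)$, $(\bq-\bu_j,\bq-\bu_{j+1})$ and their primed versions.
A link of level $j$ has increment $\bb\in2^{-j}[\ba/8,2\ba]$. Its density is at most $(2^{j+3}/v(\ba))^{2(d+1)}\le(16/v(\bb))^{2(d+1)}$.
As $4\mathcal I<1$, there is a choice for which no link belongs to the set $\mathcal B_j$ of its level.

The remaining increments $\bu_{j_0},\bu'_{j_0}$ cost time $O(\log^2n)$.
Use the triangle inequality along the inner chain from $\bq$ to $\bq'$, with $\|\pi\bb\|\le\tau(\bb)$ for each link. This gives $X(x,x+y)\le\tau(\ba)+s/2$.
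The outer link of level 0 has increment $\bb\le2\ba$, whence $\|\pi\bb\|\ge\tau(\bb)-2s$.
So the triangle inequality along the outer chain gives $X(x,x+y)\ge\tau(\ba)-2s-s/2$.
Finally $\tau(\ba)=\|y\|+s$. \qed

The {\em bend} of a path from $0$ to $Y$ is the maximum of $\|x\|+\|x'-x\|+\|Y-x'\|-n$ over its vertices $x,x'$, taken in order and possibly equal.

\begin{Lemma}\label{L:bend}
Suppose $r\ge0$ and $r+8s\le Rc$. On $\cU(R,2n,s,1)$, each path from $0$ to $Y$ with time at most $n+r$ has bend at most $r+6s$.
In particular, if $10s\le Rc$, then geodesics from $0$ to $Y$ have bend at most $8s$.
\end{Lemma}
{\bf Proof.}
Otherwise, moving $x,x'$ along the path one edge at a time, we find a pair whose value lies in $(r+6s,r+7s]$.
The event applies to the three displacements $x$, $x'-x$ and $Y-x'$. So the path has time greater than $n+r$. \qed

\section{Proof of concentration about the mean}

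The following proposition improves on (\ref{H}) by a power of $M$, at the price of centering at the mean.

\begin{Proposition}\label{P}
Assume (\ref{range}) and $\rho\le M^\eps$. Then for all $x\in\R^d$
\[ \Pr\big(|X(x,x+Y)-\Ex X(x,x+Y)|>c/2\big)\le(\rho M^{-2\eps})^p+M^{-4p}. \]
\end{Proposition}

\noindent{\bf Outline of proof.}
Steps 1--3 replace the lattice by a graph with $M$ layers.
Divide a run into $K$ blocks.
If its slack is much larger than that of the blocks, then it contains many pinned runs.
By Lemmas \ref{L:pin} and \ref{L:guess}, the position of $\gamma$ between two pinned runs can then be guessed from the nearby environment, at a cost in entropy much less than $d$.
Step 4 shows that this is incompatible with translation invariance.
A geodesic is determined by its endpoints, so a translation respecting two outer guesses must respect those between them.
But the guesses are independent, and by Lemma \ref{L:energy} independent sets of translations of similar size have an exponentially small overlap.
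So the slack grows slowly from one scale to the next (Step 5), and Lemmas \ref{L:slack} and \ref{L:tails} give concentration (Step 6).

\head{Details of proof.}
Rounding the endpoints changes $Y$ by $O(1)$ and $\rho$ by a factor $1+o(1)$. The estimates have room for this, so take $x=0$ and $Y\in\Z^d$.

\head{Step 1. A layered graph.}
Put $R=M^3$, $\delta=cM^{-3\eps}$, $\theta=M^{-2/\eps}$ and
\[ \cU=\cT_n\cap\cU(R,2n,Mc,1)\cap\cU(R,6n/M,\delta,1)\cap\cU(R,6n/M,\delta/M,\theta). \]
By Lemma \ref{L:unif},
\begin{equation}\label{PU}
\Pr(\cU^c)\le3(d\rho M^{-3\eps})^p+n^{-2p}\le M^{-\eps p}.
\end{equation}
Call $y$ {\em allowed} if $\lift y\delta\le R\bY$ and $\|y\|+\delta\le6n/M$.
An allowed $y$ is {\em wide} if $v\lift y\delta>\theta v(R\bY)$, and {\em narrow} otherwise.
Put $\delta(y)=\delta$ for wide $y$ and $\delta(y)=\delta/M$ for narrow $y$. Put
\[ U=\Z^d\cap\pi[-R\bY,R\bY],\qquad U_0=\{x\in\Z^d:\|x\|+\|Y-x\|\le n+M^2c\}\subseteq\pi[0,M^2\bY]. \]
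On $\cU$,
\begin{equation}\label{noise}
\big|X(x,x+y)-\|y\|\big|\le2\delta(y)\qquad\mbox{for $x\in U$ and allowed $y$.}
\end{equation}

Choose a linear functional $\ell\le\|\cdot\|$ with $\ell(Y)=n$.
From a finite list depending only on the norm, choose a rational linear functional $\lambda$ with $|\lambda-\ell|\le\|\cdot\|/10$.
The lattice $\Lambda=\Z^d\cap\ker\lambda$ has rank $d-1$.
Take levels $\lambda_k=(k+a)\lambda(Y)/M$, $0<k<M$, not in $\lambda(\Z^d)$. The offset $a\in[0,1/2]$ is chosen in Step 2.
The levels divide $\Z^d$ into classes $V_1,\ldots,V_M$.
Keep the edges inside each class, and direct the edges between $V_k$ and $V_{k+1}$ towards $V_{k+1}$.
Let $\Sigma_k$ be the set of their heads, and put $\Sigma_0=\{0\}$, $\Sigma_M=\{Y\}$.

Whenever $x\in\Sigma_{k-1}$, $x+y\in\Sigma_k$ and $y$ is allowed, add two parallel {\em express edges} from $x$ to $x+y$, each with time $\|y\|+2\delta(y)$.
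Finally add an independent Uniform$(0,n^{-3d})$ variable to the time of every edge.
We now have independent layers $E_1,\ldots,E_M$. For $1<k<M$ the law of layer $k$ is invariant under translation by $\Lambda$.

Let $G$ be the subgraph induced on $U$. The Uniform variables in $G$ sum to less than 1.
By (\ref{noise}), on $\cU$ each path in $G$ takes at least the lattice FPP time between its endpoints.

\head{Step 2. Comparison with the lattice.}
Let $T^*$ be the passage time from $0$ to $Y$ in $G$. We claim that for a suitable offset
\begin{equation}\label{compare}
\Pr\big(\cU,\ |T^*-X(0,Y)|>c/10\big)=o(1).
\end{equation}
Work on $\cU$, where we know $T^*\ge X(0,Y)$.
Put $r=n^{\beta/3}$. Cut a lattice geodesic into pieces, each ending on first reaching distance $r$ from its start.
By $\cT_n$ there are at most $(1+o(1))n/r$ pieces.
Their $\ell$-increments are at most $r+O(1)$ and sum to $n$.
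So all but $o(n/r)$ of them are {\em good}, meaning that the $\lambda$-increment is at least $0.7r$.

Call a level {\em clean} if every piece whose initial $\lambda$-value is within $5r$ of it is good.
The other levels have Lebesgue measure $o(n)$.
By Fubini we can fix $a$ so that the event that $\cU$ holds and some $\lambda_k$ is not clean has probability $o(1)$.

Within a piece, $\lambda$ moves by at most $1.2r$ from its initial value.
So all crossings of a clean level occur within four consecutive pieces.
Replace the stretch from the first crossing to the last by a lattice path of $O(r)$ edges which takes its $\lambda$-decreasing steps first.
This path crosses the level once, and has time $O(r\log^2n)=o(c)$.
The geodesic has bend at most $8Mc$ by Lemma \ref{L:bend}, so the repaired path lies in $G$. This proves (\ref{compare}).

\head{Step 3. Boundary conditions.}
Choose $o_k\in\Sigma_k$ within $O(1)$ of the segment from $0$ to $Y$.
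A {\em problem} consists of $0\le i<j\le M$ and deterministic functions $f_-$ on $\Sigma_i\cap U_0$ and $f_+$ on $\Sigma_j\cap U_0$, satisfying
\begin{equation}\label{problem}
\begin{array}{ll}
f_-(x)\ge\|x\|-Mc,\qquad & f_-(o_i)\le\|o_i\|+Mc,\\[2pt]
f_+(x)\ge\|Y-x\|-Mc,\qquad & f_+(o_j)\le\|Y-o_j\|+Mc .
\end{array}
\end{equation}
Attach a source and sink to layers $i+1,\ldots,j$ of $G$, using these functions as times.
We are then in the setting of section \ref{sec:layered}, with optimal time $T$ and optimal path $\gamma$ passing through points $\gamma_k\in\Sigma_k$.

The express edges through the $o_k$ show that $T\le n+3Mc$.
On $\cU$, replace the express edges of $\gamma$ by lattice geodesics, and join $0$ to $\gamma_i$ and $\gamma_j$ to $Y$ by lattice geodesics.
By (\ref{problem}) the resulting path has time at most $n+9Mc$, and so bend at most $15Mc$.
The {\em step} $y=\gamma_k-\gamma_{k-1}$ therefore has $0.9\|y\|\le\lambda(y)+15Mc\le1.65n/M+o(n)$.
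So on $\cU$
\begin{equation}\label{steps}
\gamma\subseteq U_0,\quad\mbox{and each step $y$ has }\ \lift y\delta\le16M\bY,\quad\|y\|+\delta\le2n/M .
\end{equation}
In particular each step is allowed, and by (\ref{noise}) $\gamma$ spends time at least $\|y\|-2\delta(y)$ on it.
Any step can be replaced by an express edge not used by $\gamma$. So on $\cU$
\begin{equation}\label{base}
\Delta(E_k)\le5\delta,\quad\mbox{and every $5\delta$-pinned run contains a layer whose step is wide.}
\end{equation}

\head{Step 4. Many locally determined positions are unlikely.}
Put $N_0=\lceil\log^3d\rceil$ and $N_1=4N_0+2$.
Fix a problem and a run $I$ in it, divided into at most $K$ runs called {\em blocks}.
Fix consecutive disjoint runs $I_1,\ldots,I_{N_1}$, each a union of blocks, and layers $E_k\subseteq I_1$ and $E_{k'}\subseteq I_{N_1}$.
For $1\le i\le2N_0$ let $W_i=I_{2i}\cup I_{2i+1}$, and let $u_i$ be the common end of these two runs.

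\begin{Lemma}\label{L:key}
Let $\cA\subseteq\cU$ be an event on which

(i) $I_2$ and $I_{N_1-1}$ are $22\delta$-pinned;

(ii) the steps of $\gamma$ in layers $k$ and $k'$ are wide;

(iii) for each $i$ and each block $B\not\subseteq W_i$, $\gamma_{u_i}$ equals a fixed function of the times outside $B$.

\noindent Then $\Pr(\cA)\le e^{-K}$.
\end{Lemma}
{\bf Proof.}
Suppose not. Fix the times outside $I$ so that the conditional probability of $\cA$ exceeds $e^{-K}$, and write $\omega$ for the times in $I$.
Put $H=d^{3/4}\ge K+2N_0K^2$.
Lemma \ref{L:guess} gives $U_0$-valued functions $\phi_i$ of the times in $W_i$ such that
\[ \cA^*:=\cA\cap\{\gamma_{u_i}=\phi_i\mbox{ for all }i\}\quad\mbox{ has }\quad\Pr(\cA^*)\ge e^{-H}. \]

{\em Cells.}
For $z\in\Lambda$, let $S_z$ translate by $z$ the times in all layers strictly between $k$ and $k'$. This preserves the law of $\omega$. Define
\[ C_i(\omega)=\{z\in\Lambda:\phi_i(S_z\omega)=\phi_i(\omega)+z\},\qquad D_i=C_i\cap C_{2N_0+1-i}\quad(i\le N_0). \]
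The sets $D_1,\ldots,D_{N_0}$ are independent. They contain $0$ and are contained in
\[ \cZ:=\Lambda\cap\pi[-M^2\bY,M^2\bY]. \]
The set $\cZ$ lies in a cube of side $n^2$. It contains every $z\in\Lambda$ with $\|z\|\le c$, so $|\cZ|\ge n^{\beta d/2}$.
If $z\in D_i(\omega)$ then $D_i(S_z\omega)=D_i(\omega)-z$. So a change of variables in each term gives, for $F\ge0$,
\begin{equation}\label{mtp}
\Ex\,\frac1{|D_i|}\sum_{z\in D_i}F(S_z\omega)=\Ex F .
\end{equation}

We will twice use the following observation.
Suppose $\omega$ and $S_\zeta\omega$ are both in $\cA$, where $\zeta\in\cZ-\cZ$, and let their optimal paths be $\gamma$ and $\gamma'$.
Between layers $k$ and $k'$, both $\gamma+\zeta$ and $\gamma'-\zeta$ lie in $G$, by (\ref{steps}).
So by uniqueness of optimal paths,
\begin{equation}\label{meet}
\mbox{if $\gamma$ and $\gamma'-\zeta$ meet in two of these layers, then they coincide in between.}
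\end{equation}

{\em Outer cells overlap inner cells.}
Let $D_i^*=\{z\in D_i:S_z\omega\in\cA^*\}$.
By (\ref{meet}), $D_i^*\subseteq D_{i+1}$ on $\cA^*$.
Apply (\ref{mtp}) to the indicator of $\cA^*\cap\{|D_i^*|<e^{-2H}|D_i|\}$. It shows that this event has probability at most $e^{-2H}$.
So on $\cA^*$, apart from probability $e^{-2H}$,
\begin{equation}\label{overlap1}
|D_i\cap D_{i+1}|\ge e^{-2H}|D_i| .
\end{equation}

{\em Independent cells overlap little.}
By (\ref{mtp}) and independence, the law of $(D_i,D_{i+1})$ is unchanged if each set is recentered at an independent uniform point of itself.
So by Lemma \ref{L:energy}
\[ \Ex\frac{|D_i\cap D_{i+1}|}{(|D_i||D_{i+1}|)^{(1-\kappa)/2}}=\Ex\frac{E(D_i,D_{i+1})}{(|D_i||D_{i+1}|)^{(3-\kappa)/2}}\le2 . \]
Apart from probability $2e^{-2H}$, therefore,
\begin{equation}\label{overlap2}
|D_i\cap D_{i+1}|\le e^{2H}(|D_i||D_{i+1}|)^{(1-\kappa)/2}.
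\end{equation}

{\em Cells are large.}
We claim that on $\cA^*$, apart from probability $e^{-2H}$,
\begin{equation}\label{large}
|D_1|\ge\sigma:=|\cZ|\exp(-2d\log^2d-2H).
\end{equation}
Consider the points $\ba=\lift y\delta\le16M\bY$ with $y$ wide.
Take a maximal family of them for which the intervals $[\ba/2,2\ba]$ are disjoint.
By comparing volumes with $[0,R\bY]$, it has at most $\theta^{-(d+1)}$ members.
By maximality, each such $\ba$ satisfies $\ba_0\le4\ba$ for some member $\ba_0$.
For each member, cover $[-M^2\bY,M^2\bY]$ by translates of $[-\ba_0/8,\ba_0/8]$. The usual packing argument shows that $(16/\theta)^{d+1}$ translates suffice.
For each $z\in\cZ$ fix a point $\mathbf z\in[-M^2\bY,M^2\bY]$ with $\pi\mathbf z=z$.

If $z\in\cZ$ and $S_z\omega\in\cA$, give $z$ the following {\em label}.
For each of the two wide steps in (ii), in the environment $S_z\omega$, record a member $\ba_0\le4\ba$ and a corresponding translate containing $\mathbf z$.
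Since $\log(1/\theta)\le\frac13\log^2d$, there are at most $(16/\theta^2)^{2(d+1)}\le\exp(2d\log^2d)$ labels.

Suppose $z,z'$ have the same label. Put $\zeta=z'-z$ and $\bb=\mathbf z'-\mathbf z$.
Let $(T,\gamma)$ and $(T',\gamma')$ refer to $S_z\omega$ and $S_{z'}\omega$.
For each of the four wide steps $y$, the point $\ba=\lift y\delta$ satisfies $-\ba\le\bb\le\ba$. Hence
\[ \|y\pm\zeta\|\le\|y\|+\delta\pm\tau(\bb),\qquad\lift{y\pm\zeta}\delta\le3\ba, \]
and $y\pm\zeta$ is allowed, by (\ref{steps}).
In the environment $S_z\omega$ consider the following path $\alpha$.
It follows $\gamma'$ before layer $k$ and after layer $k'$, follows $\gamma'-\zeta$ between them, and crosses these two layers by express edges.
Its two new steps differ from those of $\gamma'$ by $-\zeta$ and $+\zeta$, so the terms $\tau(\bb)$ cancel.
Thus $\alpha$ has time at most $T'+2(\delta+2\delta+2\delta)+1\le T'+11\delta$.
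Symmetrically $T'\le T+11\delta$. So $\alpha$ has regret at most $22\delta$.
By (i) it meets $\gamma$ in $I_2$ and in $I_{N_1-1}$. By (\ref{meet}), $\gamma'_{u_i}=\gamma_{u_i}+\zeta$ for every $i$.
If both environments are in $\cA^*$, this implies $\zeta\in D_1(S_z\omega)$.

Now let $\cA'=\cA^*\cap\{|D_1|<\sigma\}$.
We have shown that, among the $z\in\cZ$ with $S_z\omega\in\cA'$, each label occurs at most $\sigma$ times.
Taking expectations, $|\cZ|\,\Pr(\cA')\le\sigma\exp(2d\log^2d)$. This proves (\ref{large}).

{\em Conclusion.}
Since $(3N_0+1)e^{-2H}<e^{-H}$, some $\omega$ satisfies (\ref{large}), and also (\ref{overlap1}) and (\ref{overlap2}) for all $i<N_0$.
These last two give
\[ \log|D_{i+1}|\ge(1+\kappa)\log|D_i|-8H . \]
For large $n$ we have $\kappa\log|D_1|\ge c_0\beta d/3$.
So $\log|D_i|$ increases by at least $c_0\beta d/4$ at each step.
But $(N_0-1)c_0\beta d/4>2d\log^2d+2H$. So $|D_{N_0}|>|\cZ|$, a contradiction. \qed

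\head{Step 5. The slack grows slowly.}
Put $L=2^J\lceil30\log M\rceil$. Then $\log(7LN_1)\le11/\eps$, and by (\ref{PU})
\begin{equation}\label{Lsmall}
\Pr(\cU^c)\le e^{-L},\qquad 2^KM^2e^{-K}\le e^{-L}.
\end{equation}
Put $g_j=5\delta(7LN_1)^j$ and $\eta_j=100K^6\exp(-L/2^j)$.
We claim that in every problem, for $0\le j\le J$,
\begin{equation}\label{rec}
\Pr(\Delta(I)>g_j)\le\eta_j\quad\mbox{for each run $I$ of at most $K^j$ layers.}
\end{equation}
The case $j=0$ follows from (\ref{base}).
Assume (\ref{rec}) for some $j<J$. Divide a run $I$ of at most $K^{j+1}$ layers into at most $K$ blocks of at most $K^j$ layers.
Put $h=3Lg_j$. By Lemma \ref{L:slack}, $\Pr(|T-m_B|>h)\le6\eta_j$ for each block $B$.
Apply Lemma \ref{L:pin} to each block and each run of blocks disjoint from it; there are at most $K^3$ such pairs.
Let $\mathcal G$ be the event that $\cU$ holds, every block has slack at most $g_j$, and none of the exceptional events in Lemma \ref{L:pin} occurs. Then
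\[ \Pr(\mathcal G^c)\le e^{-L}+K\eta_j+8K^3\sqrt{\eta_j}. \]

Suppose $\mathcal G$ holds and $\Delta(I)>g_{j+1}\ge N_1(2h+g_j)$.
Starting from the left, repeatedly remove the shortest run of blocks which is $2h$-pinned.
A run which is not $2h$-pinned has slack at most $2h$.
So by (\ref{subadd}) each removed run has slack at most $2h+g_j$, and the remainder has slack at most $2h$.
Thus at least $N_1$ runs $I_1,I_2,\ldots$ are removed.
By (\ref{base}), $I_1$ and $I_{N_1}$ contain layers $k,k'$ with wide steps.

There are at most $2^KM^2$ possibilities for $(I_1,\ldots,I_{N_1},k,k')$. For each of them, the corresponding event satisfies the hypotheses of Lemma \ref{L:key}.
For (iii), note that if $B\not\subseteq W_i$ then one of $I_{2i},I_{2i+1}$ has $u_i$ as its end farther from $B$.
So by (\ref{Lsmall}), $\Pr(\Delta(I)>g_{j+1})\le\Pr(\mathcal G^c)+e^{-L}\le10K^3\sqrt{\eta_j}=\eta_{j+1}$. This proves (\ref{rec}).

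Now $\eta_J\le M^{-20}$. Since $\eps^2\log d=36$,
\[ \log(3Lg_J/\delta)\le11(J+1)/\eps\le12J/\eps\le\eps\log M . \]
Apply Lemma \ref{L:slack} with $B$ the union of all layers of the problem. We find that in every problem the median $m$ of $T$ satisfies
\begin{equation}\label{bulk}
\Pr(|T-m|>M^\eps\delta)\le6M^{-20}.
\end{equation}

\head{Step 6. Tails.}
For $x\in\Sigma_{k-1}\cap U_0$ and $x'\in\Sigma_k\cap U_0$, take the passage time from $x$ to $x'$ in layer $k$ of $G$. Let $t_k(x,x')$ be the nearest value to it within $3\delta$ of $\|x'-x\|$.
Each problem has a truncated version
\[ \bar T=\min_{(x_k)}\Big(f_-(x_i)+\sum_{i<k\le j}t_k(x_{k-1},x_k)+f_+(x_j)\Big). \]
On $\cU$, truncation does not affect allowed steps, by (\ref{noise}) and the express edges.
So $\bar T\le T\le n+3Mc$ by (\ref{steps}).
A sequence attaining $\bar T$ then has $\|x_i\|+\sum\|x_k-x_{k-1}\|+\|Y-x_j\|\le n+6Mc$. So its steps are allowed, as in Step 3.
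Thus $\bar T=T$ on $\cU$. It follows that (\ref{bulk}) holds for $\bar T$, with $M^{-10}$ on the right.

Let $F$ be the truncated version of $T^*$, regarded as a function of the $M$ layers.
Changing one layer changes $F$ by at most $6\delta$.
Fix the layers outside an interval, arbitrarily. Then $F$ becomes the truncated version of a problem, because the truncation guarantees (\ref{problem}).
So Lemma \ref{L:tails} applies with $h=M^\eps\delta=cM^{-2\eps}$, and
\[ \Pr(|F-\Ex F|>c/10)\le6\exp(-M^{2\eps}/240)\le M^{-5p}. \]
With (\ref{PU}) and (\ref{compare}) this gives
\[ \Pr(|X(0,Y)-\Ex F|>c/5)\le3(d\rho M^{-3\eps})^p+2M^{-5p}. \]
The right side is at most $M^{-\eps p}$. Also $|\Ex F-n|\le Mc$. So (\ref{L2}) and Cauchy--Schwarz give $|\Ex X(0,Y)-\Ex F|\le c/4$.
Proposition \ref{P} follows. \qed

\section{Proof of Theorem \ref{Tmain}}

We need two further estimates. One locates the mean, and the other treats probabilities too small for Proposition \ref{P}.
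The first adapts Alexander's convex hull method \cite{alexander}.

\begin{Lemma}\label{L:mean}
If $n$ is large, $n^\beta\le c\le n^{0.75}$ and $\rho\le2$, then $n\le\bar X(Y)\le n+0.3c$, where $\bar X(y):=\sup_x\Ex X(x,x+y)$.
\end{Lemma}
{\bf Proof.}
The function $\bar X$ is subadditive, at least $\|\cdot\|$, and within $O(1)$ of each $\Ex X(x,x+\cdot)$.
Put $c'=c/d^3$.
Choose a set $\mathcal N$ of at most $(9dM)^{d+1}$ points whose translates of $[-\bY,\bY]/(2M)$ cover $[-2d\bY,2d\bY]$.
Each of the following has probability at least $0.9$.
\begin{itemize}
\item $X(0,dY)\le dn+dc/50$, and a geodesic from $0$ to $dY$ has bend at most $dc/10$.
For this apply Lemmas \ref{L:unif} and \ref{L:bend} to $(dY,dc)$, with $R=1$ and $s=dc/100$, noting $\rho(dY,dc)\le2d^{\eps-0.4}$.
\item $\cU(3d,2n/M,c',1)$ holds. This is Lemma \ref{L:unif}.
\item $\bar X(y)\le X(x,x+y)+c'$ whenever $x,x+y\in\pi\mathcal N$, $\lift y{c'}\le2d\bY$ and $\frac12\le d^2\|y\|/n\le2$.
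Here $\rho(y,c')\le2d^3(2d)^\eps\le M^\eps$. So by Proposition \ref{P} each pair fails with probability at most $2M^{-\eps p}$.
\end{itemize}
Fix a realization with all three properties.
For $0\le i<d^3$ let $x_i$ be the first vertex of the geodesic with $\|x_i\|\ge in/d^2$, and let $x_{d^3}=dY$.
Then $\|x_{i+1}-x_i\|=n/d^2+O(c)$.
Choose $\bu_i^\pm\in[0,\bY/M]$ with $\lift{x_i}0\pm\bu_i^\pm\in\mathcal N$.
Put $\bu_i=\bu_i^-+\bu_{i+1}^+$ and $y_i=x_{i+1}-x_i+\pi\bu_i$.
The second and third properties give
\[ \bar X(y_i)\le X(x_i,x_{i+1})+\tau(\bu_i)+5c' . \]
Put $\ba_i=(y_i,\bar X(y_i))\in\cK$ and $b=2d^2/M$. Summing over $i$,
\[ \frac1d\sum_i\ba_i\le\lift Y{c/50+5c/d}+b\bY\le(1+b)\lift Y{c/10}. \]
So $\lift Y{c/10}=\sum_i\ba_i/(d(1+b))+\ba_*$ for some $\ba_*\in\cK$.
Since $\sum\tau(\ba_i)\ge\sum\|y_i\|\ge dn(1-2b)$, we have $\tau(\ba_*)\le4bn$.

By Carath\'eodory's theorem, the sum can be rewritten as a nonnegative combination of at most $d+1$ of the $\ba_i$.
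Move the fractional parts of the coefficients into the remainder. As $\tau(\ba_i)\le3n/d^2$, we get
\[ \lift Y{c/10}=\sum_ik_i\ba_i+(y,\tau),\qquad k_i\in\{0,1,2,\ldots\},\quad\|y\|\le\tau\le4n/d . \]
Subadditivity gives $\bar X(Y)\le n+c/10+\bar X(y)-\|y\|$.
Also $\lift y{c/10}\le\bY$, so $\rho(y,c/10)\le20(5/d)^\beta\le1$.
By (\ref{L2}), $\bar X(y)-\|y\|\le c/5$. \qed

\begin{Lemma}\label{L:far}
Assume (\ref{range}), $Y\in\Z^d$ and $\rho\le2M^{-3}$. Then $\Pr(|X(0,Y)-n|>c)\le(\rho/3)^p$.
\end{Lemma}
{\bf Proof.}
Take $R=M^3$. For $1\le i\le M$ let $\Xi_i$ be the supremum of $|X(x,x+y)-\|y\||$ over
\[ x\in\pi[-R\bY,R\bY],\quad\big|\|x\|-(i-1)n/M\big|\le c,\quad\lift yc\le R\bY,\quad\|y\|\le1.5n/M . \]
On $\cU(R,2n,Mc,1)$ a geodesic has bend at most $8Mc$.
Cut this geodesic, and also the straight segment, where they first reach distances $in/M$ from $0$. This shows that $|X(0,Y)-n|\le\sum_i\Xi_i$.
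By Lemma \ref{L:unif}, apart from $\cT_n^c$ and an event of probability $2(\rho/10)^p$, this inequality holds and $\max_i\Xi_i\le c/100$.
If moreover $|X(0,Y)-n|>c$, then more than 50 of the $\Xi_i$ exceed $c/(2M)$. Two of them have indices at least 10 apart.

Define $\Xi_i'$ like $\Xi_i$, but using only paths whose distance from $0$ stays within $3n/M$ of $(i-1)n/M$.
On $\cT_n$ we have $\Xi_i'=\Xi_i$. Variables $\Xi_i'$ with indices at least 10 apart are independent.
Since $\rho\ge1/c\ge1/n$, Lemma \ref{L:unif} gives $\Pr(\Xi_i'>c/(2M))\le2(\rho M)^p$.
So the probability in question is at most
\[ n^{-2p}+2(\rho/10)^p+4M^2(\rho M)^{2p}\le(\rho/3)^p . \]
\qed

\head{Completion of the proof.}
We show that if $A$ exceeds a constant $A_0$, not depending on $N$, then
\begin{equation}\label{half}
\Pr\big(|X(x,x+Y)-n|>c\big)\le(\rho/2)^p
\end{equation}
for all $x,Y\in\R^d$ and $c\ge1$, where $n=\|Y\|$ and $\rho=\rho(Y,c)$.
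This contradicts the minimality of $A$.

We may assume $\rho<2$, so that $c\ge A(1+n)^\beta/2$.
If $c\ge(1+n)^{0.7}$, then (\ref{known}) with $q=7p$ bounds the probability by $C_{7p}c^{-p}\le C_{7p}(\rho/A)^p$, which suffices.
Otherwise $n$ is large because $A$ is, and $n^\beta\le c\le n^{0.75}$. There are two cases.

If $\rho\le M^{-3}$, round the endpoints and decrease $c$ by $O(1)$. This changes $\rho$ by a factor $1+o(1)$, and Lemma \ref{L:far} gives (\ref{half}).

If $\rho>M^{-3}$, then Lemma \ref{L:mean} and Proposition \ref{P} bound the probability by $(\rho M^{-2\eps})^p+M^{-4p}\le(\rho/2)^p$.

So $A\le A_0$ for every $N$. Let $N\to\infty$ in (\ref{H}) and use (\ref{v}):
\[ \Pr\big(\big|X(0,y)-\|y\|\big|>c\big)\le\big(A_0(1+\|y\|)^{9\eps}(2\|y\|+c)^\eps/c\big)^{d^2}. \]
Taking $c=t|y|^{10\eps}$ proves Theorem \ref{Tmain}. \qed

\section{Final remarks}

{\bf (a).} The essential use of high dimension is at the end of Lemma \ref{L:key}.
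Guessing positions costs entropy of order $N_0K^2$, while Lemma \ref{L:energy} supplies a gain of order $\beta d$.
That lemma uses the absence of torsion.
This is as it should be, since on a cylinder $\Z\times(\Z/k\Z)^{d-1}$ with Exponential times the variance is linear for every $d$.

\head{(b).} The factor $v^\eps$ in (\ref{H}) is what lets us assume nothing about the limit shape.
A step which the norm leaves little room to displace has small fluctuations, and so cannot pin a run.
Any other step can absorb the translations used in Step 4.

\head{(c).} The constant $d_0$ is very large, and the rate $1/\sqrt{\log d}$ is far from the predicted $O(1/d)$.
The main loss comes from the square root in Lemma \ref{L:pin}, which forces $L$ to be of order at least $2^J$.
Theorem \ref{Tmain} is an upper bound only. It does not decide whether $\chi_d$ vanishes in some finite dimension.

\end{document}
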